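\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\numberwithin{equation}{section}

\begin{document}

\title[The $q$KZ equation and the mirror model]{The $q$KZ equation on a segment and transport in the Lorentz mirror model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We apply the $q$KZ equation on a segment, in a representation of the Brauer algebra, to the Lorentz mirror model on $\ZZ^2$ at mirror density $8/9$. We express the probability that a ray crosses a strip, starting from a step in its wall, in terms of a matrix of binomial coefficients. If $c(L)$ is the probability of crossing a straight strip of width $L$, we deduce that $c(1)+\dots+c(L)$ is of exact order $\log^2L$. This proves, on average over scales, the predicted logarithmic growth of the conductance, and it bounds the mean square displacement by $O(n\log^2n)$. A switching argument then shows that the plane almost surely contains at most one infinite trajectory. The conjecture that it contains none remains open.
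\end{abstract}

\maketitle

\section{Introduction}

Polynomial solutions of the $q$-deformed Knizhnik--Zamolodchikov ($q$KZ) equation describe the stationary states of loop models with loop weight one. De Gier and Pyatov \cite{dGP} studied this equation on a segment for the Temperley--Lieb algebras. They generated all components from one base function and found striking properties of certain sums of components. Such sums are connection probabilities, and a main reason to study them is to learn about the lattice model at large distances. For the Temperley--Lieb algebra the model is critical percolation. There the method has produced an exact boundary-to-boundary current \cite{dGNP} and the half-plane one-arm exponent \cite{IP,Zh}.

If the loops may cross, the Temperley--Lieb algebra is replaced by the Brauer algebra, and percolation by the Lorentz mirror model \cite{RC}. Each vertex of $\ZZ^2$ carries a randomly oriented diagonal mirror with probability $p$, and light travels along the edges. For $p=1$ all trajectories are finite, and it is a long-standing conjecture that this holds for every $p>0$, see \cite{Gr}. For $p<1$ the monotonicity and planarity used in percolation are lost, and little has been proved. Quas \cite{Qu} studied infinite trajectories under the assumption that they exist. Kozma and Sidoravicius \cite{KS} showed that a ray reaches distance $n$ with probability at least $1/(2n+1)$. There are also results on cylinders \cite{Li,Ry} and in high dimension \cite{EGH}. Field theory and simulations predict that the number of trajectories crossing a square of side $L$ grows like $\log L$ \cite{JRS,NSSO}.

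Martins, Nienhuis and Rietman \cite{MNR} observed that the model is integrable at $p=8/9$. Its stationary state was later related to degrees of algebraic varieties \cite{dGN,DFZJ,KZJ}, and the polynomial solution on a segment was constructed by Ponsaing and Zinn-Justin \cite{PZJ}.

Here we use that solution to prove the logarithmic law at $p=8/9$, on average over scales. We then show that a conductance growing this slowly leaves room for at most one infinite trajectory. To our knowledge neither statement was known for any $p\in(0,1)$. We are not able to exclude a single infinite trajectory. Apart from the Yang--Baxter equation, the only result we import is the existence theorem of \cite{PZJ}, stated as Proposition~\ref{PZJ}.

Sections 2 and 3 describe the model and its $q$KZ equation, and are largely a review. The theorems are stated in Section 4, and Section 5 discusses what is left open. The proofs are in Section 6. Small systems are worked out in the Appendix.

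Throughout we write
\[
r(u)=(1+u)(2-u)=r(1-u).
\]
The letter $C$ denotes positive constants, and $f\asymp g$ means $f/C\le g\le Cf$.

\section{The mirror model and the Brauer algebra}

\subsection{Mirrors and rays}
The four edges N, E, S, W at a vertex can be paired in three ways:
\[
\alpha=\{\mathrm{WS},\mathrm{NE}\},\qquad
\beta=\{\mathrm{WN},\mathrm{SE}\},\qquad
\gamma=\{\mathrm{NS},\mathrm{WE}\}.
\]
In the mirror model of density $p$ the vertices take these states independently, with probabilities $p/2$, $p/2$, $1-p$. The edges then split into \emph{trajectories}, each of which is a closed loop or is infinite in both directions. A \emph{ray} is a trajectory followed forwards from a given oriented edge.

Let a ray enter an infinite vertical strip of $L$ columns from the left. We denote by $c(L)$ the probability that it first leaves the strip on the right. This is non-increasing in $L$, with $c(0)=1$. The \emph{conductance} $Lc(L)$ is the mean number of crossings that start in $L$ consecutive rows.

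More generally, in a column with \emph{parameter} $x$ we give $\alpha,\beta,\gamma$ the weights
\begin{equation}\label{weights}
\frac{4(1+2x)}{9-4x^2},\qquad \frac{4(1-2x)}{9-4x^2},\qquad \frac{1-4x^2}{9-4x^2}.
\end{equation}
These are probabilities for $|x|\le\frac12$, and $x=0$ corresponds to $p=8/9$. Reflection in either lattice axis changes $x$ into $-x$.

\subsection{Representation on link patterns}
Consider the half strip with columns $1,\dots,L$ and rows $1,2,\dots$. Its \emph{sites} are the $L$ vertical edges below the first row. The ray going up from a site either ends at another site or leaves through a side wall, in which case the site is \emph{absorbed}. The outcome is recorded by a \emph{link pattern}, a partial matching of the sites in which the unmatched sites are the absorbed ones. The pattern with all sites absorbed is denoted by $\varnothing$.

The following operators act on link patterns. For $1\le i<L$, the operator $f_i$ exchanges the sites $i$ and $i+1$. The operator $e_i$ joins the two strands ending at these sites and creates a new arch $(i,i+1)$. The operators $e_0$ and $e_L$ absorb the site $1$, respectively $L$, together with its partner. Closed loops and strands without sites are erased. In particular $e_i^2=e_i$, $f_i^2=1$ and $e_if_i=f_ie_i=e_i$.

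\subsection{Baxterised elements}
Put
\[
R_i(u)=\frac{2(1-u)+2u\,e_i+u(1-u)f_i}{r(u)},\qquad
K_j(u)=\frac{1-2u+4u\,e_j}{1+2u}\quad(j=0,L).
\]
These operators preserve the sum of components and satisfy the unitarity relations $R_i(u)R_i(-u)=K_j(u)K_j(-u)=1$. The $R_i$ satisfy the Yang--Baxter equation \cite{MNR,DFZJ}. The weights \eqref{weights} are the three coefficients of $R_i(\frac12-x)$.

\subsection{Transfer matrix}
Let $T(x)$, where $x=(x_1,\dots,x_L)$, add a row with weights \eqref{weights} at the bottom of the half strip. A block of $L$ rows in state $\alpha$ sends every pattern to $\varnothing$. Hence, for $-\frac12<x_i\le\frac12$, the matrix $T(x)$ has a unique fixed vector $P(x)$ whose components sum to one. This vector is the law of the link pattern. It is rational in $x$, and we regard it as a rational function from now on.

Let $\pi_i$ exchange $x_i$ and $x_{i+1}$, and let $\pi_0$ and $\pi_L$ change the signs of $x_1$ and $x_L$. Then
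\begin{equation}\label{inter}
\begin{aligned}
R_i(x_i-x_{i+1})T(x)&=T(\pi_ix)R_i(x_i-x_{i+1}),\\
K_0(-x_1)T(x)&=T(\pi_0x)K_0(-x_1),\\
K_L(x_L)T(x)&=T(\pi_Lx)K_L(x_L).
\end{aligned}
\end{equation}
The first line is the Yang--Baxter equation. The second involves only the leftmost vertex. If $\delta$ is the diagram in which all its edges are absorbed, then both sides, multiplied by $(1-2x_1)(9-4x_1^2)$, equal
\[
(1-4x_1^2)\bigl(4\alpha+4\beta+(1+2x_1)\gamma\bigr)-4x_1(1-2x_1)(5+2x_1)\,\delta .
\]
The third line is the mirror image of the second.

\section{The $q$KZ equation}

\subsection{Definition}
The $q$KZ equation on a segment with absorbing ends is the system
\begin{equation}\label{qKZ}
R_i(x_i-x_{i+1})\Psi=\pi_i\Psi,\qquad K_0(-x_1)\Psi=\pi_0\Psi,\qquad K_L(x_L)\Psi=\pi_L\Psi .
\end{equation}
By \eqref{inter}, $P$ is a solution. The following is the case of ``identified'' boundaries in \cite{PZJ}, with the parameter $A$ of that paper set to $1$.

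\begin{prop}[Ponsaing and Zinn-Justin]\label{PZJ}
For every $L$, the system \eqref{qKZ} has a nonzero polynomial solution $\Psi$ of total degree at most $L(L-1)$.
\end{prop}

\subsection{Preliminary analysis}
Recursions for $\Psi$ are also studied in \cite{PZJ}. We derive the ones we need from Proposition~\ref{PZJ}, in order to fix all normalisations.

First, $\Psi=ZP$, where $Z$ is the sum of the components of $\Psi$. To see this, use \eqref{qKZ} to move $x_1$ to the right end, reflect it, move it back and reflect it again. The resulting product of $R$'s and $K$'s fixes both $\Psi$ and $P$. For $x_1$ near $\frac14$ and the other $x_i$ near $0$, this product is stochastic and contains $e_Lf_{L-1}\cdots f_1$ with positive weight. The $L$-th power of this word sends every pattern to $\varnothing$, so the fixed space is a line.

By \eqref{qKZ}, the polynomial $Z$ is symmetric, and even in each variable. We use the letters $P,\Psi,Z$ for all sizes, the size being the number of arguments.

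Next, suppose that a linear form $\ell$ satisfies $\ell e_i=0$ and $\ell f_i=\ell$. Then \eqref{qKZ} shows that
\begin{equation}\label{factor}
\ell(\Psi)/r(x_i-x_{i+1})\ \text{ is a polynomial, symmetric in }x_i,x_{i+1}.
\end{equation}
Indeed the quotient is symmetric, and $r(u)$ and $r(-u)$ are coprime. As for the base function in \cite{dGP}, it follows that $\Psi_\varnothing$ is divisible by $\prod_{i<j}r(x_i-x_j)$. This product already has degree $L(L-1)$, and $P_\varnothing\neq0$. We may therefore normalise $\Psi$ so that
\begin{equation}\label{base}
\Psi_\varnothing(x)=Z(x)P_\varnothing(x)=\prod_{i<j}2r(x_i-x_j).
\end{equation}
In particular $Z(0,\dots,0)>0$. In sizes $0$ and $1$ we have $Z=1$, and in size $2$ (see the Appendix)
\begin{equation}\label{Z2}
Z(u,v)=5-2u^2-2v^2=2r(-u-v)+(1+2u)(1+2v).
\end{equation}

\begin{lemma}\label{rec}
Let $x=(x_1,\dots,x_m)$.
\begin{enumerate}
\item[(i)] $P(\frac12,x)$ is $P(x)$ with an absorbed first site, and
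\[
Z(\pm\tfrac12,x)=Z(x)\prod_k2r(\tfrac12-x_k).
\]
\item[(ii)] Insert a column with parameter $v$ at any position. Then $P$ is regular at $v=\infty$, where it equals $P(x)$ with the new site absorbed. The components of $\Psi$ have degree at most $2m$ in $v$, and
\begin{equation}\label{Q}
Z(v,x)=(-2)^mZ(x)\,Q(v|x),
\end{equation}
where $Q$ is even and monic of degree $2m$ in $v$.
\item[(iii)] Insert two adjacent columns with parameters $y-1,y$ at any position. Then $P$ equals $P(x)$ with an arch on the two new sites, and
\begin{equation}\label{Zrec}
Z(y-1,y,x)=(3-2y)(1+2y)\,Z(x)\prod_k4r(y+x_k)r(y-x_k).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first column is frozen in state $\alpha$, so it absorbs its own site and every ray that enters it. Now use \eqref{base}.

(ii) Take $|x_k|<\frac12$. At $v=\infty$ the new column is frozen in state $\gamma$. The matrix $T$ is still stochastic, and enough rows with $\alpha$ in the other columns still send every pattern to $\varnothing$. So the eigenvalue $1$ is simple, the others have modulus less than $1$, and $P$ is analytic in $1/v$. The stated vector is fixed at $v=\infty$. The rest follows from \eqref{base}.

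(iii) Let the new sites be $i,i+1$. Multiply the $i$-th equation of \eqref{qKZ} by $r(x_i-x_{i+1})$ and specialise. This gives $(2-e_i-f_i)\Psi=0$, so $(2-f_i)(1-e_i)\Psi=0$ and $\Psi=e_i\Psi$. Thus only patterns with the arch occur. By unitarity a row passes freely through the arch. The vector on the remaining sites is therefore fixed by $T(x)$, and equals $G\Psi(x)$ with $G=Z(y-1,y,x)/Z(x)$.

The function $G$ is symmetric in $x$ and $G\Psi_\varnothing(x)$ is a polynomial, so $G$ is a polynomial. The vector $\Psi$ vanishes when three consecutive parameters are $y-1,y,y+1$, since the middle site cannot lie on two arches. Hence $G$ vanishes at $x_k=\pm(y+1)$. As $Z$ is even and symmetric, $G$ is invariant under $y\mapsto1-y$, so it also vanishes at $x_k=\pm(2-y)$. By (ii), $G$ has degree at most $4$ in $x_k$, and the coefficient of $x_k^4$ is four times the function $G$ with $x_k$ omitted. Induction from \eqref{Z2} gives \eqref{Zrec}.
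\end{proof}

\section{Crossing probabilities and infinite trajectories}

\subsection{An exact formula}
Let $p=8/9$. Consider a strip whose left wall has a step: it consists of the columns $0,\dots,m$ in the rows $\ge1$, and of the columns $1,\dots,m$ in the rows $\le0$. Send a ray up into the vertex $(0,1)$ from below, and let $\kappa_m$ be the probability that it first leaves this region on the right.

Define the $L\times L$ matrix
\[
M_L=\left(2\binom{2i+2j+1}{2i}+\binom{2i+2j+2}{2i+1}\right)_{0\le i,j<L}.
\]

\begin{theorem}\label{exact}
For every $L\ge1$ the matrix $M_L$ is invertible, and
\[
\kappa_0+\kappa_1+\dots+\kappa_{L-1}=2\,(M_L^{-1})_{00}.
\]
\end{theorem}

\subsection{The logarithmic law}

\begin{theorem}\label{loglaw}
For $p=8/9$ and $L\ge2$,
\[
c(1)+c(2)+\dots+c(L)\asymp\log^2L .
\]
\end{theorem}

Thus the average of the conductance $mc(m)$ over $m\le L$, with weights $1/m$, is of order $\log L$. In particular the conductance is unbounded, so Fick's law fails. By monotonicity we also have $c(L)\le C\log^2L/L$.

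\begin{cor}\label{msd}
Let $p=8/9$, and let $X_j$ be the position after $j$ steps of a ray starting at the origin. Then $\EE\max_{j\le n}|X_j|^2\le Cn\log^2n$ for $n\ge2$.
\end{cor}

\subsection{Infinite trajectories}

\begin{theorem}\label{unique}
For $p=8/9$ there is almost surely at most one infinite trajectory in $\ZZ^2$. The same holds for every $p\in(0,1)$ such that
\begin{equation}\label{crit}
\sum_{k\ge0}\frac1{1+2^kc(2^k)}=\infty .
\end{equation}
\end{theorem}

\section{Observations and conjectures}

Theorem~\ref{unique} reduces the localisation conjecture at $p=8/9$ to excluding one scenario: a single trajectory that covers a positive fraction of all edges. Our proof does not reach this case. It uses a positive density of vertices at which two different infinite trajectories meet. In contrast, the density of vertices at which one trajectory meets itself after more than $n$ steps tends to zero with $n$.

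In agreement with \cite{JRS,NSSO}, we expect $Lc(L)/\log L$ to converge. Theorem~\ref{loglaw} shows only that its upper limit is positive and its lower limit is finite. By Theorem~\ref{exact} and \eqref{compare} below, the pointwise estimate $c(L)\asymp\log L/L$ is equivalent to the same estimate for the increments of $(M_L^{-1})_{00}$. The logarithmic law is predicted for every $p\in(0,1)$, so \eqref{crit} should always hold.

\section{Proofs}

\subsection{Proof of Theorem \ref{exact}}
A link pattern does not record which wall absorbs a site. We recover this information by computing the probability that two marked sites are connected, and then sending the parameter of one of them to infinity. Gluing two half strips and interpolating is the method of \cite{dGNP,IP}. Infinite parameters were used to relate different sizes in \cite{DFZJZ}.

\subsubsection{Two marked sites}
Let $x=(x_1,\dots,x_m)$. Take two independent link patterns, reflect the second into the lower half plane, and glue them along their last $m$ sites. In each of the following cases two sites remain unglued, and we consider the probability that they are connected:
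\begin{align*}
A(u,v|x)&\quad\text{for patterns with laws }P(u,x)\text{ and }P(v,-x),\\
B(u,v|x)&\quad\text{for patterns with laws }P(u,v,x)\text{ and }P(-x).
\end{align*}
The sign in $-x$ accounts for the reflection.

A generator acting on glued sites, including the one at the right wall, can be slid from one pattern to the other. By \eqref{qKZ} and unitarity, $A$ and $B$ are therefore symmetric and even in the $x_k$. It follows that $A(u,v|x)=A(v,u|x)$. Put
\[
\rho(u,v|x)=\frac{Z(u,v,x)\,Z(x)}{Z(u,x)\,Z(v,x)}.
\]

\begin{prop}\label{two}
We have $1-A=a$ and $1-B=b$, where
\[
a(u,v|x)=\frac{\rho(u,v|x)-2r(-u-v)}{(1+2u)(1+2v)},\qquad
b(u,v|x)=\frac{2r(u-v)\,a(u,v|x)}{\rho(u,v|x)} .
\]
\end{prop}

\begin{proof}
For $m=0$ this follows from \eqref{base} and \eqref{Z2}. We use induction, and write $x=(y,x')$. The arch of Lemma~\ref{rec}(iii) carries a marked site from the upper pattern to the lower one. Hence
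\begin{equation}\label{ABrec}
A(y-1,v|y,x')=B(v,-y|x'),\qquad B(v,y-1|y,x')=A(v,-y|x').
\end{equation}
Let $\rho'=\rho(y,v|x')$. By \eqref{Zrec}, $\rho(y-1,v|y,x')=4r(y+v)r(y-v)/\rho'$. Therefore
\begin{align*}
a(y-1,v|y,x')&=\frac{2r(y+v)\,\bigl(\rho'-2r(y-v)\bigr)}{\rho'\,(1+2v)(1-2y)}=b(v,-y|x'),\\
b(v,y-1|y,x')&=\frac{\rho'-2r(y-v)}{(1+2v)(1-2y)}=a(v,-y|x').
\end{align*}
So $a$ and $b$ also satisfy \eqref{ABrec}.

Consider $(1-A)Z(u,x)$ and $aZ(u,x)$ as functions of $u$. The first is a polynomial of degree at most $2m$, by Lemma~\ref{rec}(ii). So is the second. Indeed, Lemma~\ref{rec}(i) gives $\rho(\pm\frac12,v|x)=2r(\frac12-v)$, which removes the pole at $u=-\frac12$, and $\rho=-2u^2+O(1)$ shows that $a$ is bounded as $u\to\infty$. By induction and symmetry, the two polynomials agree at the $2m$ points $u=\pm x_k-1$. They also agree at $u=\frac12$, where $A=0$ and $a=1$. Hence $1-A=a$.

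Now multiply $1-B$ and $b$ by $Z(u,v,x)/r(u-v)$, and regard them as functions of $v$. The first product is a polynomial by \eqref{factor}, applied to the event that the marked sites are not connected. The second is a polynomial because $a=1-A$. By Lemma~\ref{rec}(ii), both $1-B$ and $b$ tend to $1$ as $v\to\infty$. So both polynomials have degree $2m$ and the same leading coefficient. They agree at the $2m$ points $v=\pm x_k-1$, and are therefore equal.
\end{proof}

\subsubsection{Locating the exit}
Set all $x_k=0$, and write
\[
Q_m(v)=Q(v|0,\dots,0)=v^{2m}+W_mv^{2m-2}+\cdots,\qquad W_0=0 .
\]

\begin{lemma}\label{exit}
We have $\kappa_m=W_m-W_{m+1}-2$.
\end{lemma}

\begin{proof}
The ray defining $\kappa_m$ leaves the region almost surely, because blocks of rows in state $\alpha$ occur both above and below it. Let $\lambda_+$ and $\lambda_-$ be the probabilities that it leaves on the left in a row $\ge1$, respectively $\le0$. Then $\kappa_m=1-\lambda_+-\lambda_-$.

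For large $v$, a vertex in a column with parameter $v$ has the weight
\[
\gamma+\frac2v(\beta-\alpha)+O(v^{-2}).
\]
Place such a column at the left of a homogeneous half strip. Let $T_\alpha,T_\beta,T_\gamma$ be the transfer matrices with the first vertex in the indicated state, and let $P_\infty$ be the fixed vector of $T_\gamma$. Then
\[
P=P_\infty+\frac2v\sum_{k\ge0}T_\gamma^k(T_\beta-T_\alpha)P_\infty+O(v^{-2}).
\]
The series converges by the proof of Lemma~\ref{rec}(ii). In $P_\infty$ and in the terms with $T_\alpha$, the first site is absorbed. In $T_\gamma^kT_\beta P_\infty$ it is joined to the strand that meets the left wall of the homogeneous half strip in row $k+1$. All other strands that meet this wall are absorbed. Summing over $k$ gives
\[
A(0,v|0,\dots,0)=\frac{2\lambda_-}v+O(v^{-2}),\qquad
B(v,0|0,\dots,0)=\frac{2\lambda_+}v+O(v^{-2}).
\]

On the other hand, put $D=5+2(W_{m+1}-W_m)$. By \eqref{Q},
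\[
\rho(0,v|0,\dots,0)=-2Q_{m+1}(v)/Q_m(v)=5-2v^2-D+O(v^{-2}).
\]
Proposition~\ref{two} and \eqref{Z2} now give
\[
A=\frac D{2v}+O(v^{-2}),\qquad B=\frac{2+D}{2v}+O(v^{-2}).
\]
So $\lambda_-=D/4$, $\lambda_+=\frac12+D/4$ and $\kappa_m=(1-D)/2$.
\end{proof}

\subsubsection{A linear problem for $W_L$}
Take $x=(x_1,\dots,x_L)$ small and generic. Let $\varphi(v)=\prod_k(v^2-x_k^2)$ and
\[
F(v)=\frac{4v\,Q(v|x)\,\varphi(v)}{\varphi(v-1)\,\varphi(v+1)} .
\]
For $y=\pm x_k$, equation \eqref{Zrec} reads
\[
Q(y\pm1|x)=h_k\,\frac{3\pm2y}{1\pm y}\,\varphi(y\pm2)\,\varphi(y\mp1),
\]
with the same constant $h_k$ for both signs. The residues of $F$ at $y+1$ and $y-1$ are therefore in the ratio $(2y+3):(2y-3)$. This means that
\[
\frac{F(v+1)}{2v+3}-\frac{F(v-1)}{2v-3}
\]
is holomorphic for $|v|<\frac12$. By continuity this remains true at $x=0$, where
\begin{equation}\label{F0}
F(v)=\frac{4v^{2L+1}Q_L(v)}{(v^2-1)^{2L}} .
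\end{equation}

At $x=0$, let $g(v)-1$ be the common principal part of the two fractions at $v=0$. Since $F$ is odd, $g$ is even, so $g(v)=1+\sum_{j<L}g_jv^{-2j-2}$. We have
\begin{equation}\label{Fg}
F(v)=(2v+1)\,g(v-1)+(2v-1)\,g(v+1),
\end{equation}
because the difference of the two sides has no poles and vanishes at infinity. Comparing the coefficients of $1/v$ at infinity gives $g_0=W_L+2L$. By Lemma~\ref{exit},
\begin{equation}\label{S}
S_L:=\kappa_0+\dots+\kappa_{L-1}=-g_0 .
\end{equation}

Introduce the odd polynomial $\phi(t)=\sum_{j<L}g_j\,t^{2j+1}/(2j+1)!$. Then $g(v)=1+\int_0^\infty e^{-vt}\phi(t)\,dt$ for $v>0$. For $|v|<1$, equation \eqref{Fg} becomes
\[
F(v)=4v+\int_0^\infty e^{-t}\phi(t)\,(4v\cosh vt+2\sinh vt)\,dt .
\]
By \eqref{F0}, the coefficients of $v,v^3,\dots,v^{2L-1}$ vanish. With the notation $\langle f,h\rangle=\int_0^\infty fh\,e^{-t}dt$, this says that
\begin{equation}\label{weak}
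\langle\phi,2f'+f\rangle=-2f'(0)\quad\text{for all odd polynomials $f$ of degree $<2L$.}
\end{equation}
In the basis $t^{2i+1}/(2i+1)!$ this is the system $\sum_j(M_L)_{ij}\,g_j=-2\delta_{i0}$. For odd $f$, integration by parts gives
\begin{equation}\label{pos}
\langle f,2f'+f\rangle=2\|f\|^2 .
\end{equation}
So $M_L$ is invertible, and Theorem~\ref{exact} follows from \eqref{S}. \qed

\subsection{Proof of Theorem \ref{loglaw}}
We first note that
\begin{equation}\label{compare}
\tfrac49\,c(m)\le\kappa_m\le\tfrac94\,c(m+1).
\end{equation}
For the first inequality, put the vertex $(0,1)$ in state $\beta$. The ray then enters the straight strip of columns $1,\dots,m$. For the second, let a ray enter the straight strip of columns $0,\dots,m$ at $(0,0)$, and put that vertex in state $\beta$. The ray turns north, and the event defining $\kappa_m$, which is independent of this vertex, makes it cross.

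It remains to show that $S_L\asymp\log^2L$. We compare $S_L$ with
\[
\Lambda_L=\max_h\frac{h(0)^2}{\langle h,th\rangle},
\]
where $h$ runs over the nonzero real even polynomials of degree $<2L$.

\begin{lemma}
We have $\Lambda_L/2\le S_L\le2\Lambda_L$.
\end{lemma}

\begin{proof}
Taking $f=\phi$ in \eqref{weak} and using \eqref{pos} gives $\|\phi\|^2=-\phi'(0)=S_L$.

Next let $f(t)/t$ be the reproducing kernel at $0$ for the scalar product $\langle h_1,th_2\rangle$ on even polynomials of degree $<2L$. Then $f$ is odd, $f'(0)=\Lambda_L$, and $\langle f,h\rangle=h(0)$ for all such $h$. The choice $h=f'$ gives $\|f\|^2=2\Lambda_L$, and the choice $h=\phi'$ gives $\langle f,\phi'\rangle=-S_L$. Integrating by parts in \eqref{weak}, we find
\[
-2\Lambda_L=3\langle\phi,f\rangle-2\langle\phi',f\rangle=3\langle\phi,f\rangle+2S_L .
\]
By the Cauchy--Schwarz inequality, $2(S_L+\Lambda_L)\le3\sqrt{2S_L\Lambda_L}$. This is equivalent to the claim.
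\end{proof}

Estimates of the following kind are classical in weighted approximation, see \cite{FGR}. We give a direct proof.

\begin{lemma}
We have $\Lambda_L\asymp\log^2L$ for $L\ge2$.
\end{lemma}

\begin{proof}
The measure $dt/(\pi\cosh t)$ is comparable with $e^{-|t|}dt$. Its orthonormal polynomials are the Meixner--Pollaczek polynomials,
\[
\sum_{n\ge0}p_n(t)z^n=\frac{\exp(\frac{2t}\pi\arctan z)}{\sqrt{1+z^2}},\qquad
\frac{2t}\pi\,p_n=(n+1)p_{n+1}+np_{n-1}.
\]
Wrap the contour in Cauchy's formula around the cuts $\pm i[1,\infty)$. Since $|\mathrm{Re}\arctan z|\le\pi/2$, we obtain for real $t$
\begin{equation}\label{MP}
|p_n(t)|\le\frac2\pi\,e^{|t|}\int_1^\infty\frac{s^{-n-1}\,ds}{\sqrt{s^2-1}}\le\frac{Ce^{|t|}}{\sqrt{n+1}} .
\end{equation}
Also $|p_{2j}(0)|=4^{-j}\binom{2j}j\asymp(j+1)^{-1/2}$.

\emph{Upper bound.} Expand $h$ in the $p_n$. By \eqref{MP} there is a constant $C_0\ge1$ such that
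\[
h(t)^2\le C_0\log L\,\|h\|^2\qquad(0\le t\le1).
\]
So the interval $[0,\varepsilon]$, with $\varepsilon=1/(2C_0\log L)$, contributes at most half of $\|h\|^2$. Hence $\langle h,th\rangle\ge\varepsilon\|h\|^2/2$, and $h(0)^2\le4C_0^2\log^2L\,\langle h,th\rangle$.

\emph{Lower bound.} We may assume that $L$ is large. Let $n$ be the largest even integer below $L$. The Christoffel--Darboux formula gives
\[
k(t):=\sum_{j\le n}p_j(0)p_j(t)=\frac{\pi(n+1)\,p_n(0)\,p_{n+1}(t)}{2t}.
\]
Thus $k(0)\asymp\log L$, and by \eqref{MP} we have $|k(t)|\le Ce^t\min(\log L,1/t)$ for $t>0$. The even polynomial $h(t)=k(t/4)^2$ has degree $<2L$. It satisfies $h(0)^2\asymp\log^4L$ and
\[
\langle h,th\rangle\le C\int_0^\infty t\,\min(\log L,1/t)^4\,dt\le C\log^2L. \qedhere
\]
\end{proof}

The two lemmas and \eqref{compare} prove Theorem~\ref{loglaw}. \qed

\subsection{Proof of Corollary \ref{msd}}
By symmetry we may choose the initial direction uniformly. One step along a ray is a bijection of the oriented edges and commutes with translations. So the pair consisting of the direction and the environment seen from the ray is stationary.

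Call a step \emph{good} if the ray goes on to cross the strip of width $\ell$ that lies directly ahead of it. Each step is good with probability $c(\ell)$. Suppose that the ray moves a distance $2\ell$ in some coordinate direction within $n$ steps, say to column $2\ell$. For $i=1,\dots,\ell$, its last step from column $i-1$ to column $i$ before that time is good. By Markov's inequality,
\[
\PP\Bigl(\max_{j\le n}|X_j|_\infty\ge2\ell\Bigr)\le\frac{n\,c(\ell)}\ell .
\]
Multiply by $\ell$, sum over $\ell\le n$ and apply Theorem~\ref{loglaw}. \qed

\subsection{Proof of Theorem \ref{unique}}
Put $N_k=1+2^kc(2^k)$. For $p=8/9$, Theorem~\ref{loglaw} and the monotonicity of $c$ give $\sum_{k\le2K}N_k\le CK^2$. By the Cauchy--Schwarz inequality, $\sum_{K<k\le2K}1/N_k\ge1/C$ for every $K\ge1$. So \eqref{crit} holds, and it is enough to prove the second assertion.

The argument is in the spirit of the Mermin--Wagner theorem. It rests on reconnecting two trajectories at a common vertex, a move familiar from split-and-merge processes \cite{Sch}. Let $p_0=\min(p/2,1-p)$. Call a vertex a \emph{contact} if it lies on two different infinite trajectories, and let $\vartheta$ be the probability that the origin is a contact.

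\begin{lemma}\label{merge}
If two infinite trajectories exist with positive probability, then $\vartheta>0$.
\end{lemma}

\begin{proof}
Take two infinite trajectories $\Gamma,\Gamma'$ without a common vertex, and a shortest lattice path from $\Gamma$ to $\Gamma'$. Its first edge leaves a vertex $v$ of $\Gamma$ and belongs to another trajectory. If that trajectory is infinite, then $v$ is a contact. If it is finite, changing the state of $v$ splices it into $\Gamma$, which decreases the distance to $\Gamma'$. So finitely many changes produce a contact. Since $p_0>0$, contacts exist with positive probability, and $\vartheta>0$ by translation invariance.
\end{proof}

Let $v\ne w$ be contacts of the same two trajectories. Each of these passes exactly once through $v$ and once through $w$. Let $d(v,w)$ be the sum of the numbers of steps from $v$ to $w$ along the two trajectories. For all other pairs of distinct vertices put $d(v,w)=\infty$.

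\begin{lemma}\label{switch}
We have $\EE\sum_{w\ne0}1/d(0,w)\le8/p_0$.
\end{lemma}

\begin{proof}
Fix an edge $e$ leaving the origin, and let $\tau$ be the first time at which the ray along $e$ returns to the origin. For $s,t\ge1$, let $E_{s,t}$ be the event that the origin is a contact and that after $s$ steps this ray is at a vertex $w$ which the other trajectory reaches in $t$ steps from the origin.

On $E_{s,t}$, change the state of $w$ so as to join the two edges by which these two paths arrive. Neither path has $0$ or $w$ in its interior, so in the new configuration $\tau=s+t$. Given $s$, the vertex $w$ can be read off from the new configuration. Hence each new configuration has at most two preimages, and the ratio of the weights is at most $1/p_0$. Therefore
\[
\PP(E_{s,t})\le\frac2{p_0}\,\PP(\tau=s+t).
\]
A value $\tau=n$ arises from $n-1$ pairs $(s,t)$, so $\sum_{s,t}\PP(E_{s,t})/(s+t)\le2/p_0$. Now sum over the four edges $e$.
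\end{proof}

Assume that $\vartheta>0$. We show that $\sum_k1/N_k<\infty$, which by Lemma~\ref{merge} proves the theorem. Put
\[
R=2^k,\qquad n_k=R^2/N_k,\qquad \mu_k=\EE\,\#\{w\ne0:\ d(0,w)\le2n_k\}.
\]

Let $U$ be a square of $R\times R$ vertices, and $U'$ the concentric square of side $3R$. Consider the maximal stretches of infinite trajectories inside $U'$ that meet $U$. Each of them enters $U'$ through one of $12R$ boundary edges, and then crosses the strip of width $R$ along that side. So their expected number is at most $12Rc(R)$. Together they make at most $18R^2$ visits to vertices. Cut each stretch into as few pieces as possible, each of at most $\lceil n_k\rceil$ consecutive visits. The number $\Pi$ of pieces satisfies
\[
\EE\,\Pi\le12Rc(R)+18N_k\le30N_k .
\]

Let $Y$ be the number of contacts in $U$. Since $Y\le R^2$ and $\EE Y=\vartheta R^2$, we have $\PP(Y\ge\vartheta R^2/2)\ge\vartheta/2$. Together with Markov's inequality for $\Pi$, this shows that with probability at least $\vartheta/4$
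\[
Y\ge\vartheta R^2/2\qquad\text{and}\qquad\Pi\le120N_k/\vartheta .
\]

Each contact in $U$ determines a pair of pieces. By the Cauchy--Schwarz inequality, at least $Y^2/\Pi^2$ ordered pairs $(v,w)$ of contacts in $U$ determine the same pair of pieces. For each of them, either $v=w$ or $d(v,w)\le2n_k$. Taking expectations, we obtain $R^2(1+\mu_k)\ge\eta R^4/N_k^2$, where $\eta>0$ depends only on $\vartheta$. That is,
\begin{equation}\label{last}
\frac\eta{N_k}\le\frac{1+\mu_k}{n_k}.
\end{equation}

As $c$ is non-increasing, $N_{k+1}\le2N_k$, and hence $n_{k+1}\ge2n_k$. Therefore $\sum_k1/n_k<\infty$, and $\sum_{k:\,2n_k\ge d}1/n_k\le4/d$ for every $d$. By Lemma~\ref{switch},
\[
\sum_k\frac{\mu_k}{n_k}\le4\,\EE\sum_{w\ne0}\frac1{d(0,w)}<\infty .
\]
Summing \eqref{last} over $k$ gives $\sum_k1/N_k<\infty$, contrary to \eqref{crit}. \qed

\appendix

\section{Small systems}

\subsection{Case $L=2$}
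A new row creates an arch if its states are $\beta,\alpha$. Otherwise an existing arch survives only if the states are $\gamma,\gamma$. From \eqref{weights}, the stationary probability of the arch is
\[
\frac{(1-2x_1)(1+2x_2)}{5-2x_1^2-2x_2^2}.
\]
The complementary probability has numerator $2r(x_1-x_2)$, which gives \eqref{Z2}.

\subsection{Case $L=3$}
At $x=0$, the components of $\Psi$ on the patterns $\varnothing$, $(12)$, $(23)$, $(13)$ are $64$, $28$, $28$, $4$, so $Z=124$. Furthermore
\[
M_3=\begin{pmatrix}4&6&8\\10&40&98\\16&126&504\end{pmatrix},\qquad\det M_3=124^2 .
\]
Theorem~\ref{exact} gives $S_1=\frac12$, $S_2=\frac45$, $S_3=\frac{63}{62}$, and so
\[
\kappa_0=\tfrac12,\qquad\kappa_1=\tfrac3{10},\qquad\kappa_2=\tfrac{67}{310}.
\]

For $m=2$, the proof of Lemma~\ref{exit} then gives $\lambda_-=(1-2\kappa_2)/4=\frac{22}{155}$. This value can be checked directly. In the half strip of width $2$, the first and second sites are joined to the left wall with probabilities $\frac35$ and $\frac15$. Hence $\lambda_-=\frac7{31}\cdot\frac35+\frac1{31}\cdot\frac15=\frac{22}{155}$.

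\begin{thebibliography}{99}

\bibitem{dGN} J. de Gier and B. Nienhuis, \emph{Brauer loops and the commuting variety}, J. Stat. Mech. (2005) P01006.

\bibitem{dGNP} J. de Gier, B. Nienhuis and A. Ponsaing, \emph{Exact spin quantum Hall current between boundaries of a lattice strip}, Nucl. Phys. B \textbf{838} (2010).

\bibitem{dGP} J. de Gier and P. Pyatov, \emph{Factorised solutions of Temperley--Lieb $q$KZ equations on a segment}, arXiv:0710.5362.

\bibitem{DFZJ} P. Di Francesco and P. Zinn-Justin, \emph{Inhomogeneous model of crossing loops and multidegrees of some algebraic varieties}, Commun. Math. Phys. \textbf{262} (2006) 459--487.

\bibitem{DFZJZ} P. Di Francesco, P. Zinn-Justin and J.-B. Zuber, \emph{Sum rules for the ground states of the O(1) loop model on a cylinder and the XXZ spin chain}, arXiv:math-ph/0603009.

\bibitem{EGH} D. Elboim, A. Gloria and F. Hern\'andez, \emph{Diffusivity of the Lorentz mirror model in high dimensions}, preprint (2025).

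\bibitem{FGR} G. Freud, A. Giroux and Q. I. Rahman, \emph{Sur l'approximation polynomiale avec poids $\exp(-|x|)$}, Canad. J. Math. \textbf{30} (1978).

\bibitem{Gr} G. Grimmett, \emph{Percolation}, 2nd ed., Springer, 1999.

\bibitem{IP} Y. Ikhlef and A. Ponsaing, \emph{Finite-size left-passage probability in percolation}, J. Stat. Phys. \textbf{149} (2012).

\bibitem{JRS} J. L. Jacobsen, N. Read and H. Saleur, \emph{Dense loops, supersymmetry, and Goldstone phases in two dimensions}, Phys. Rev. Lett. \textbf{90} (2003) 090601.

\bibitem{KZJ} A. Knutson and P. Zinn-Justin, \emph{A scheme related to the Brauer loop model}, Adv. Math. \textbf{214} (2007) 40--77.

\bibitem{KS} G. Kozma and V. Sidoravicius, \emph{Lower bound for the escape probability in the Lorentz mirror model on $\ZZ^2$}, Israel J. Math. \textbf{209} (2015).

\bibitem{Li} L. Li, \emph{Polynomial bound for the localization length of Lorentz mirror model on the 1D cylinder}, preprint (2020).

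\bibitem{MNR} M. J. Martins, B. Nienhuis and R. Rietman, \emph{Intersecting loop model as a solvable super spin chain}, Phys. Rev. Lett. \textbf{81} (1998) 504.

\bibitem{NSSO} A. Nahum, P. Serna, A. M. Somoza and M. Ortu\~no, \emph{Loop models with crossings}, Phys. Rev. B \textbf{87} (2013) 184204.

\bibitem{PZJ} A. Ponsaing and P. Zinn-Justin, \emph{Type $\hat C$ Brauer loop schemes and loop model with boundaries}, Ann. Inst. H. Poincar\'e D \textbf{3} (2016) 163--255.

\bibitem{Qu} A. Quas, \emph{Infinite paths in a Lorentz lattice gas model}, Probab. Theory Related Fields \textbf{114} (1999).

\bibitem{RC} Th. W. Ruijgrok and E. G. D. Cohen, \emph{Deterministic lattice gas models}, Phys. Lett. A \textbf{133} (1988).

\bibitem{Ry} K. Ryan, \emph{The Manhattan and Lorentz mirror models: a result on the cylinder with low density of mirrors}, J. Stat. Phys. \textbf{185} (2021).

\bibitem{Sch} O. Schramm, \emph{Compositions of random transpositions}, Israel J. Math. \textbf{147} (2005).

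\bibitem{Zh} W. Zhou, \emph{An exact strip observable and the half-plane one-arm probability for critical bond percolation on the square lattice}, arXiv:2609.18421.

\end{thebibliography}
\end{document}
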